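\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pen}{\mathrm{pen}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}

\title{Additive Embeddings of Planar and Minor-Free Metrics\\ with (Nearly) Optimal Treewidth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Filtser and Le [FOCS'22] showed that every $n$-vertex minor-free graph of diameter $D$ embeds stochastically, with expected additive distortion $\eps D$, into graphs of treewidth $O(\eps^{-2}(\log\log n)^2)$. We reduce the treewidth to $O(\eps^{-1}\log\frac1\eps\log\log\frac1\eps)$, which does not depend on $n$. We also prove that $\Omega(\eps^{-1}\log\frac1\eps)$ is necessary, so the new bound is tight up to its doubly logarithmic factor.

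For planar graphs, and more generally for apex-minor-free graphs, we obtain a deterministic embedding of treewidth $O(1/\eps)$, which is optimal. The best previous bounds independent of $n$ were $O(\eps^{-4})$ for planar graphs and $2^{O(1/\eps)}$ for apex-minor-free graphs.

The main tool is a way to route through a recursive decomposition of arbitrary depth so that both the total error and the number of portals are geometric series.
\end{abstract}

\section{Introduction}

Many metric optimization problems can be solved or well approximated on graphs of small treewidth. This motivates embedding planar and minor-free graphs into such graphs. With small multiplicative distortion, the treewidth has to grow with the number $n$ of vertices~\cite{CG04}. For several applications, however, it is enough to keep the error below a small fraction of the diameter $D$. An embedding $f:V(G)\to V(H)$ has \emph{additive distortion $\eps D$} if
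\[
d_G(u,v)\le d_H(f(u),f(v))\le d_G(u,v)+\eps D\qquad\text{for all }u,v\in V(G).
\]

Fox-Epstein, Klein and Schild~\cite{FKS19} proved that for planar $G$ the treewidth of $H$ can be polynomial in $1/\eps$. Filtser and Le~\cite{FL22} obtained $O(\eps^{-1}(\log\log n)^2)$ together with a lower bound of $\Omega(1/\eps)$. Chang et al.~\cite{CCLMST23} then obtained $O(\eps^{-4})$, and later $2^{O(1/\eps)}$ for graphs that exclude a fixed apex graph as a minor~\cite{CCLMST24}. Thus a linear dependence on $1/\eps$ has so far come with a dependence on $n$.

\begin{question}\label{q:planar}
Do planar graphs embed with additive distortion $\eps D$ into treewidth $O(1/\eps)$?
\end{question}

For general $K_r$-minor-free graphs, deterministic embeddings can require treewidth $\Omega(\sqrt n)$, as shown by Cohen-Addad, Filtser, Klein and Le~\cite{CFKL20}. They therefore considered \emph{stochastic} embeddings, in which the lower bound on $d_H$ always holds and the upper bound holds in expectation. Their treewidth bound $O_r(\eps^{-2}\log n)$ was improved to $O_r(\eps^{-2}(\log\log n)^2)$ in the main theorem of~\cite{FL22}. Very recently, Le~\cite{Le26} achieved treewidth $O_r(\eps^{-1}\log n)$ with expected multiplicative distortion $1+\eps$, and hence with expected additive distortion $\eps D$. We know of no earlier bound that is both polynomial in $1/\eps$ and independent of $n$.

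\begin{question}\label{q:minor}
What treewidth is needed to embed minor-free graphs with expected additive distortion $\eps D$? Is $O_r(1/\eps)$ enough?
\end{question}

\subsection{Our Results}

We answer Question~\ref{q:planar} affirmatively, and we settle Question~\ref{q:minor} up to a factor of $\log\log\frac1\eps$. Throughout, $\eps\in(0,\frac14)$. Table~\ref{tab} compares the results with earlier work.

\begin{theorem}[Minor-free graphs]\label{thm:minor}
Every edge-weighted $K_r$-minor-free graph of diameter $D$ has a stochastic embedding with expected additive distortion $\eps D$ into graphs of treewidth
\[
O_r\big(\eps^{-1}\log\tfrac1\eps\,\log\log\tfrac1\eps\big).
\]
The embedding can be sampled in polynomial time.
\end{theorem}

\begin{theorem}[Planar and apex-minor-free graphs]\label{thm:planar}
Every edge-weighted planar graph of diameter $D$ has a deterministic embedding with additive distortion $\eps D$ into a graph of treewidth $O(1/\eps)$, computable in polynomial time. Such an embedding also exists for graphs excluding a fixed apex graph as a minor, with a constant depending on that graph.
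\end{theorem}

Theorem~\ref{thm:planar} matches the lower bound of~\cite{FL22}. It does not extend to all minor-free graphs, even with randomness.

\begin{theorem}[Lower bound]\label{thm:lb}
For every sufficiently small $\eps$ there is a $K_6$-minor-free graph with $\mathrm{poly}(1/\eps)$ vertices for which every stochastic embedding with expected additive distortion $\eps D$ uses a graph of treewidth $\Omega(\eps^{-1}\log\frac1\eps)$.
\end{theorem}

We do not know whether the factor $\log\log\frac1\eps$ in Theorem~\ref{thm:minor} is necessary. We also make no attempt to match the near-linear running time of the planar embedding in~\cite{FL22}.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|l|l|l|}
\hline
\textbf{Family} & \textbf{Type} & \textbf{Treewidth} & \textbf{Ref}\\\hline
Planar & Deterministic & $O(\eps^{-1}(\log\log n)^2)$, \ $\Omega(\eps^{-1})$ & \cite{FL22}\\
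 & & $O(\eps^{-4})$ & \cite{CCLMST23}\\
 & & $O(\eps^{-1})$ & Theorem~\ref{thm:planar}\\\hline
Apex-minor-free & Deterministic & $2^{O(1/\eps)}$ & \cite{CCLMST24}\\
 & & $O(\eps^{-1})$ & Theorem~\ref{thm:planar}\\\hline
Minor-free & Stochastic & $O(\eps^{-2}(\log\log n)^2)$ & \cite{FL22}\\
 & & $O(\eps^{-1}\log n)$ & \cite{Le26}\\
 & & $O(\eps^{-1}\log\frac1\eps\log\log\frac1\eps)$ & Theorem~\ref{thm:minor}\\
 & & $\Omega(\eps^{-1}\log\frac1\eps)$ & Theorem~\ref{thm:lb}\\\hline
\end{tabular}
\caption{Embeddings with additive distortion $\eps D$. The excluded minor is fixed.}\label{tab}
\end{table}

\subsection{Techniques}

The usual approach decomposes the graph recursively along paths and places portals on them. A shortest path pays a detour at each level where it is cut. The embedding of~\cite{FL22} shortcuts the recursion tree so that only $O(\log\log n)$ detours are paid. Our analysis does not use the depth of the recursion at all.

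\paragraph{Routing.}
We cut each region along shortest paths \emph{to its own boundary}. Suppose that we follow a shortest path toward one of its endpoints through smaller and smaller regions. If it is cut at distance $\rho$ from the current boundary, then we have advanced by at least $\rho$ since the previous cut. Many cuts in quick succession can therefore happen only near the ends of the separator paths, and each region sees only $O(1)$ such ends.

At each distance scale, when an end appears in a new neighborhood, we copy the current portals of that scale and keep the copies while an end remains there. These \emph{snapshots} let us jump over the whole path, except for $O(1)$ pieces that are shorter by a large constant factor. Recursing on these pieces gives the two geometric series.

\paragraph{Minor-free graphs.}
After the apices are deleted, the diameter may be large. Cutting into pieces of diameter $D/\eps$ and applying the deterministic construction gives treewidth $O(\eps^{-2})$. To do better, we note that a path of length at most $D$ can be cut far from the boundary only the \emph{first} time it is cut. We fix a distribution on paths and choose the far parts of the separators to make this first cut cheap on average. The total cost is charged to clusters on $O(\log\frac1\eps)$ distance scales, regardless of the number of recursive steps.

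\subsection{Related Work}

Several of our ingredients come from earlier work. Multiplicative embeddings of planar and minor-free graphs into small treewidth were developed in~\cite{CLPP23,CCCLPP25,Le26}. In Section~\ref{sec:minor} we use the clustering chains of~\cite{CCCLPP25}. We also use two ideas of Le~\cite{Le26}: fixing the demands by the minimax principle, and separating a forest with $k^2$ roots by $O(k)$ cheap paths. Our layering argument there follows Lipton and Tarjan~\cite{LT79}.

Portals on shortest-path separators go back at least to Thorup~\cite{Tho04}. Regions bounded by a constant number of vertical paths appear in the product structure theorem~\cite{DJMMUW20}. Our treatment of clique-sums is that of~\cite{FL22}. The lower bound adds up losses over distance scales, in the spirit of Carroll and Goel~\cite{CG04}.

\section{Preliminaries}\label{sec:prelim}

Edge lengths are positive, $|P|$ is the length of a path $P$, and logarithms are binary. We write $N(X)$ for the set of vertices outside $X$ with a neighbor in $X$, and $N[X]=X\cup N(X)$. A vertex set is \emph{connected} if it induces a connected graph. In a rooted forest, a \emph{root path} joins a vertex to its root, and a \emph{vertical path} is a subpath of a root path. A union of root paths is \emph{root-closed}. Constants in $O(\cdot)$ may depend on the excluded minor. It suffices to achieve distortion $O(\eps D)$ and then rescale $\eps$.

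Given a metric $d$, a \emph{host} is a graph whose vertices are copies of points, where every edge has the length that $d$ assigns to its ends. Distances in a host are never smaller than in $d$. We apply $d$ to copies without further comment.

We use two standard facts. First, every tree decomposition with nonnegative vertex weights has a bag whose removal leaves components of at most half the total weight~\cite{RS86}. Second, for each $r$ there is an integer $c_r$ such that every $K_r$-minor-free graph has at most $c_r|V|$ edges~\cite{Mad67}. We also need sparse partitions.

\begin{lemma}[\cite{KPR93}; see \cite{Fil20}]\label{lem:sparse}
For each $r$ there is an integer $\beta$ with the following property. For every edge-weighted $K_r$-minor-free graph $G$ and every $\sigma>0$, one can efficiently partition $V(G)$ into clusters of $d_G$-diameter at most $\beta\sigma$ so that each ball of radius $2\sigma$ meets at most $\beta$ clusters.
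\end{lemma}

\paragraph{Anchored graphs.}
Fix $D>0$. An \emph{anchored graph} is a connected edge-weighted graph $G$ with a vertex $w$ such that $G-w$ is connected and all edges at $w$ have length at least $D$. It comes with a metric $d\le\min\{d_G,D\}$ on $V(G)$, which is the metric used by hosts. A \emph{short path} is a shortest path of $G$ of length at most $D$ that avoids $w$.

A \emph{region} is a nonempty connected set $R\subseteq V(G)\setminus\{w\}$. Let $\partial R$ be the set of vertices of $R$ with a neighbor outside $R$, and let $\rho_R(v)$ be the distance in $G[R]$ from $v$ to $\partial R$. Fix a shortest-path forest of $G[R]$ rooted at $\partial R$, and call its root paths \emph{radial}. A vertex $v\in R$ is \emph{near} if $\rho_R(v)\le D$ and \emph{far} otherwise. Note that $\rho_{R'}\le\rho_R$ on $R'$ whenever $R'\subseteq R$.

\begin{definition}\label{def:dec}
A \emph{$(b,k)$-decomposition} of an anchored graph is a finite rooted tree in which each node $t$ has a region $R_t$ and a \emph{separator} $S_t\subseteq R_t$. The root region is $V(G)\setminus\{w\}$, and the regions of the children of $t$ are the components of $G[R_t\setminus S_t]$. For each $t$ we require:
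\begin{enumerate}[label=(D\arabic*),itemsep=0pt]
\item $N(R_t)$ meets at most $b$ separators.
\item The vertices of $S_t$ that are near in $R_t$ lie on at most $b$ radial paths of $R_t$.
\item Every vertex $z\in S_t$ that is far in $R_t$ has a \emph{portal} $\pi(z)\in V(G)$, and $S_t$ uses at most $k$ distinct portals.
\end{enumerate}
\end{definition}

The separators partition $V(G)\setminus\{w\}$. For a short path $P$, let $t(P)$ be the highest node whose separator meets $P$; then $P\subseteq R_{t(P)}$. The \emph{penalty} $\pen(P)$ is the maximum of $d(z,\pi(z))$ over the far vertices $z\in P\cap S_{t(P)}$, or $0$ if there are none.

\section{Routing Through a Decomposition of Arbitrary Depth}\label{sec:routing}

All our upper bounds go through the following theorem.

\begin{theorem}\label{thm:routing}
Given a $(b,k)$-decomposition of a $K_r$-minor-free anchored graph $G$, we can efficiently construct a host $H$, a tree decomposition of $H$ of width $O_{r,b}(k+1/\eps)$, and a map $\phi:V(G)\setminus\{w\}\to V(H)$ such that:
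\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item the image of each clique of $G-w$ lies in one bag;
\item for every short path $P$ with ends $u,v$,
\[
d(u,\phi(u))+d_H(\phi(u),\phi(v))+d(\phi(v),v)\le |P|+4\,\pen(P)+O_{r,b}(\eps D).
\]
\end{enumerate}
\end{theorem}

\subsection{The Construction}

For $v\in S_t$ write $\rho(v)=\rho_{R_t}(v)$. Let $\cA(t)$ consist of $t$ and all nodes $s$ such that $S_s$ meets $N(R_t)$; each such $s$ is a proper ancestor of $t$. We have $|\cA(t)|\le b+1$. For each $s$, the nodes $t$ with $s\in\cA(t)$ form a subtree rooted at $s$. Put $B_t=\bigcup_{s\in\cA(t)}S_s$.

Take $\beta$ from Lemma~\ref{lem:sparse}, and set $\Lambda=b(b+1)\beta$ and $j^*=\lceil\log\frac1\eps\rceil$. Define
\[
L_j=D(4\Lambda)^{-j},\qquad e_j=\eps D(2\Lambda)^{-j},\qquad \sigma_j=L_{j+1}/(\beta+2).
\]
Then $L_j/e_j=2^{-j}/\eps$. Along a radial path, $\rho$ is the distance from the root of the path. So by (D2), for each node $s$ and each $0\le j\le j^*$ there is a set $M_j(s)\subseteq S_s$ of size at most $b(2^{-j}/\eps+1)$ such that every $v\in S_s$ with $\rho(v)\le L_j$ is within distance $e_j$ of $M_j(s)$.

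Let $\cP_j$ be the partition of Lemma~\ref{lem:sparse} for $\sigma_j$. A cluster $X\in\cP_j$ is \emph{live} at $t$ if some $v\in B_t$ has $\rho(v)\le\sigma_j$ and $d_G(v,X)\le\sigma_j$. Any such $v$ is within $\sigma_j$ of the root of one of $b(b+1)$ radial paths. Hence at most $\Lambda$ clusters of $\cP_j$ are live at each node. A \emph{lifetime} of $X$ is a maximal subtree of nodes at which $X$ is live, and its highest node is its \emph{birth}.

We create one bag for each node and fill the bags with new copies of vertices.
\begin{enumerate}[itemsep=0pt]
\item For each node $s$, copy the portals of $S_s$ and the sets $M_0(s),\dots,M_{j^*}(s)$. Put these copies into the bags of all $t$ with $s\in\cA(t)$.
\item For each $j\le j^*$ and each lifetime of a cluster $X\in\cP_j$, with birth $t$, copy one vertex of $X$ and the sets $M_j(s)$ for $s\in\cA(t)$. Put this \emph{snapshot} into all bags of the lifetime.
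\end{enumerate}
Two copies are adjacent in $H$ if they share a bag. Each copy occupies a subtree, so the bags form a tree decomposition of $H$. Each bag has size
\[
O\Big(k+\sum_{j\le j^*}(2^{-j}/\eps+1)\Big)=O(k+1/\eps).
\]
For $v\in S_s$, let $\phi(v)$ be the Step~1 copy of $\pi(v)$ if $v$ is far, and of the closest vertex of $M_0(s)$ if $v$ is near. In the latter case $d(v,\phi(v))\le\eps D$.

The nodes whose separators meet a given clique lie on one root path. If $t$ is the lowest of them, the clique lies in $S_t\cup N(R_t)$. This proves (a).

\subsection{Distortion}

Fix a short path $P$ and an end $u$ of $P$. Let $t_0=t(P),t_1,\dots,t_m$ be the downward path in the tree with $u\in S_{t_m}$. We call the bag of $t_i$ \emph{bag $i$}. Let $y_i$ be the vertex of $P\cap(S_{t_0}\cup\dots\cup S_{t_i})$ closest to $u$ along $P$. The sequence $y_0,\dots,y_m=u$ moves monotonically along $P$. Write $\ell(a,c)=|P[y_a,y_c]|$.

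For $i<m$, the part of $P$ after $y_i$ is connected, contains $u$ and avoids $S_{t_0},\dots,S_{t_i}$. It therefore lies in $R_{t_{i+1}}$, and $y_i\in N(R_{t_{i+1}})$. It follows that $y_i\in B_{t_i}\cap B_{t_{i+1}}$, and that
\begin{equation}\label{eq:progress}
y_{i+1}\ne y_i\quad\Longrightarrow\quad y_{i+1}\in S_{t_{i+1}}\ \text{ and }\ \rho(y_{i+1})\le\ell(i,i+1).
\end{equation}

Call an integer interval $[a,c]$ \emph{$E$-good} if, for every $i\in[a,c]$, every $p$ in bag $a$ and every $p'$ in bag $i$,
\[
d_H(p,p')\le d(p,y_a)+\ell(a,i)+d(y_i,p')+E.
\]
We use two rules.
\begin{enumerate}[label=(G\arabic*),itemsep=0pt]
\item If a copy within distance $e$ of $y_a$ lies in all the bags $a,\dots,c$, then $[a,c]$ is $2e$-good.
\item Suppose that each bag $i\in[a,c]$ contains a copy within distance $e$ of $y_i$. Suppose also that each step $[i,i+1]\subseteq[a,c]$ lies in one of the intervals $I_1,\dots,I_q\subseteq[a,c]$, where $I_s$ is $F_s$-good. Then $[a,c]$ is $\sum_s(F_s+2e)$-good.
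\end{enumerate}
For (G1), route through the copy. For (G2), pass to a minimal cover and sort it by left ends $a=a_1<a_2<\cdots$, so that $a_{s+1}\in I_s$. Then route through a copy close to $y_{a_s}$ in bag $a_s$, for $s=2,3,\dots$ in turn.

\begin{claim}\label{clm:window}
There is a constant $C$, depending only on $r$ and $b$, with the following property. Let $E_{j^*+1}=2L_{j^*+1}$ and $E_j=Ce_j+\Lambda E_{j+1}$ for $j\le j^*$. If $j\le j^*$, $\rho(y_a)\le L_j$ and $\ell(a,c)\le L_j$, then $[a,c]$ is $E_j$-good.
\end{claim}
\begin{proof}
We use downward induction on $j$. By \eqref{eq:progress}, $\rho(y_i)\le L_j$ for all $i\in[a,c]$. Hence a Step~1 copy within $e_j$ of $y_i$ lies in bag $i$. It stays in the bags up to and including the next index at which $y$ changes.

Partition $[a,c]$ into \emph{phases} according to the value of $\lfloor\ell(a,i)/\sigma_j\rfloor$. There are at most $L_j/\sigma_j+1=O(1)$ phases. Consider a phase $[a',c']$. Let $a''$ be the first index in $(a',c]$ with $y_{a''}\ne y_{a'}$, or $c$ if there is none. By (G1), the interval $[a',a'']$ is $2e_j$-good, and so is the step $[c',c'+1]$ if $c'<c$.

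If $a''<c'$, it remains to cover the \emph{remainder} $[a'',c']$. By \eqref{eq:progress}, every $y_i$ in the remainder has $\rho(y_i)\le\sigma_j$. It is also within $\sigma_j$ of the cluster $X\in\cP_j$ containing $y_{a''}$. So the whole remainder lies in one lifetime of $X$. There are two cases.

\emph{The birth is $t_i$ for some $i\ge a$.} Since $y_i\in B_{t_i}$ and $\rho(y_i)\le L_j$, the snapshot contains a copy within $e_j$ of $y_i$. By (G1), the interval $[i,c']$ is $2e_j$-good, and it contains the remainder.

\emph{The birth is above $t_a$.} Then $X$ is live at $t_a$, so at most $\Lambda$ clusters arise in this case. For each of them, let $I_X$ be the smallest interval containing all the remainders assigned to $X$ in this case. The vertices $y_i$ at both ends of $I_X$ are within $\sigma_j$ of $X$. As $P$ is a shortest path, the subpath between them has length at most $(\beta+2)\sigma_j=L_{j+1}$. The first of them has $\rho\le\sigma_j\le L_{j+1}$. If $j<j^*$, then $I_X$ is $E_{j+1}$-good by induction. If $j=j^*$, note that $I_X$ lies in the lifetime of $X$ containing $t_a$. Its snapshot includes a vertex of $X$, so $I_X$ is $2L_{j+1}$-good by (G1).

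We have covered $[a,c]$ by $O(1)$ intervals that are $2e_j$-good and at most $\Lambda$ intervals that are $E_{j+1}$-good. Now apply (G2) with $e=e_j$.
\end{proof}

Unrolling the recurrence gives
\[
E_0=C\sum_{j\le j^*}\Lambda^je_j+2\Lambda^{j^*+1}L_{j^*+1}\le 2C\eps D+2\cdot4^{-j^*}D=O(\eps D).
\]

\begin{proof}[Proof of Theorem~\ref{thm:routing}(b)]
We first show that
\begin{equation}\label{eq:half}
d_H(\phi(y_0),\phi(u))+d(\phi(u),u)\le d(\phi(y_0),y_0)+|P[y_0,u]|+O(\eps D).
\end{equation}
This is trivial if $y_0=u$. Otherwise let $a$ be the first index with $y_a\ne y_0$. Then $\phi(y_0)$ lies in bag $a$, and $y_a$ and $u$ are near by \eqref{eq:progress}. Claim~\ref{clm:window} for $j=0$ and the interval $[a,m]$ gives \eqref{eq:half}.

Define $y_0'$ in the same way for the other end $v$. Both $\phi(y_0)$ and $\phi(y_0')$ lie in bag $0$, so they are adjacent or equal. Each is within $\pen(P)+\eps D$ of the vertex it represents. Adding this edge to the two instances of \eqref{eq:half} proves (b).
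\end{proof}

\section{Embedding Planar Graphs (Proof of Theorem~\ref{thm:planar}, Planar Case)}\label{sec:planar}

We isolate the property of planar graphs that we need, as it will be used again later.

\begin{definition}
A connected graph is \emph{$\kappa$-flat} if, for each of its rooted spanning trees, it has a tree decomposition in which every bag is a union of at most $\kappa$ root paths.
\end{definition}

It is enough that every bag be \emph{covered} by $\kappa$ root paths. Indeed, add to each bag all ancestors of its vertices. A vertex then lies in exactly those bags that originally met its subtree, and these bags are connected in the decomposition.

Connected minors of a $\kappa$-flat graph are $\kappa$-flat. To see this, enlarge the branch sets until they cover all vertices, lift the given spanning tree by adding a spanning tree of each branch set, and project the resulting bags. Taking a spanning star shows that $K_{\kappa+2}$ is not $\kappa$-flat. So $\kappa$-flat graphs are $K_{\kappa+2}$-minor-free.

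\begin{lemma}[{\cite{Epp03}; \cite[Section~3]{DMW17}}]\label{lem:genus}
Every connected graph of Euler genus at most $g$ is $(2g+3)$-flat.
\end{lemma}

This is the tree--cotree construction. Triangulate the graph and take a spanning tree of the dual that avoids the given tree. The bag of a face consists of the root paths of its three corners and of the ends of the at most $g$ edges that are in neither tree. The references apply this to a BFS tree, but the construction works for any spanning tree.

\subsection{Separators in Flat Graphs}

In this subsection $\Gamma$ is $\kappa$-flat, $\tau$ is a rooted spanning tree of $\Gamma$, and we fix a rooted tree decomposition as in the definition. The first lemma is a version of the standard Helly-type argument for tree decompositions~\cite{RS86}.

\begin{lemma}\label{lem:helly}
Let $\cB$ be a family of nonempty connected sets in $\Gamma$. There are an integer $m\ge0$ and a root-closed set $Y$ such that $m$ distinct components of $\Gamma-Y$ contain members of $\cB$, and some $2m$ bags together meet every member of $\cB$.
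\end{lemma}
\begin{proof}
Let $V_t$ be the set of vertices that occur only in bags of the subtree of node $t$. A member of $\cB$ \emph{survives} if it avoids all bags marked so far. While some member survives, take a lowest $t$ such that $V_t$ contains a surviving member, and mark $t$ and its parent (if any). This produces nodes $t_1,\dots,t_m$ and members $X_i\subseteq V_{t_i}$. Let $Y$ be the union of the bags of their parents.

As $t_i$ is lowest, every surviving member inside $V_{t_i}$ meets the bag of $t_i$. Also, $N(V_{t_i})$ lies in the parent's bag. So after round $i$, all surviving members are disjoint from $V_{t_i}$. In particular, no later $t_j$ is in the subtree of $t_i$, and so the bag of its parent misses $V_{t_i}$. Thus $X_i$ avoids $Y$. The component of $\Gamma-Y$ containing $X_i$ lies in $V_{t_i}$, so it contains no later $X_j$.
\end{proof}

The point of the next lemma is that $c_0$ does not depend on the number of terminals.

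\begin{lemma}\label{lem:step}
There is a constant $c_0=c_0(\kappa)$ with the following property. Let $Q$ be a set of $q\ge1$ \emph{terminals} in $\Gamma$, and let $\omega$ be nonnegative vertex weights. Then there is a union $Z\supseteq Q$ of $O(\kappa q)$ root paths such that, for every component $U$ of $\Gamma-Z$,
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item $\omega(U)\le\omega(\Gamma)/2$, and
\item $N(U)$ is covered by at most $c_0$ sets, each a single terminal or a vertical path inside $Z\setminus Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $c=c_{\kappa+2}$ be the edge-density constant from Section~\ref{sec:prelim}. Partition $\tau$ into $q$ subtrees, called \emph{parts}, with one terminal each. Apply Lemma~\ref{lem:helly} to the connected sets $X$ for which $N[X]$ meets at least $2c$ parts.

We claim that $m\le2q$. Since $Y$ is root-closed, its intersection with each part is connected or empty. At most $q$ of the $m$ components contain a whole part. Each of the other $m'$ components is adjacent to at least $2c$ of these intersections. Contracting the components and the intersections gives a minor of $\Gamma$, so $2cm'\le c(m'+q)$ and $m'\le q$.

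Mark the $2m$ bags, one bag containing each terminal, and one bag that is balanced for $\omega$. Close the marked set under lowest common ancestors, which at most doubles its size. Let $Z$ be the union of the marked bags. Then (i) holds.

Every component of unmarked nodes has at most two marked neighbors. So $N(U)$ lies in two marked bags, and hence on $2\kappa$ root paths contained in $Z$. Moreover, $N(U)$ meets fewer than $2c$ parts. A root path meets a part in a vertical path, which the terminal splits into at most two pieces. So $c_0=12\kappa c$ works.
\end{proof}

\subsection{The Decomposition}\label{sec:guards}

We build decompositions from the top down. To enforce (D1), each region $R$ carries a family of \emph{guards}. These are disjoint connected sets outside $R$, each adjacent to $R$, that together cover $N(R)$. Each guard meets $N(R)$ either in $\{w\}$ or within a single earlier separator. The root region has the single guard $\{w\}$.

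Given $R$ and its $q$ guards, let $\Gamma_R$ be the graph induced on $R$ and the guards, with each guard contracted to a terminal. It is a connected minor of $G$. We denote its set of terminals by $Q$.

\begin{lemma}\label{lem:det}
Let $G$ be a $\kappa$-flat anchored graph in which every vertex of the root region is near. Then $G$ has a $(b,0)$-decomposition with $b=O_\kappa(1)$.
\end{lemma}
\begin{proof}
No region has far vertices. We maintain $q\le c_0$. Attach each root of the shortest-path forest of $R$ to an adjacent terminal. This gives $q$ trees, which we join by $q-1$ edges into a spanning tree $\tau$ of $\Gamma_R$, rooted at a terminal. Apply Lemma~\ref{lem:step} with unit weights on $R$, and take $S=Z\setminus Q$ as the separator.

A root path of $\tau$ meets each of the $q$ trees in a path. Its vertices in $R$ therefore lie on $2q$ radial paths, which gives (D2). A child region is a component of $\Gamma_R-Z$. Its guards are the old guards and the components of $G[S]$ adjacent to it. By (ii) there are at most $c_0$ of them, which gives (D1). By (i) the process terminates.
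\end{proof}

Now let $G$ be planar with diameter $D$. Add a vertex $w$, joined to one vertex by an edge of length $D$, and extend $d=d_G$ by $d(w,v)=D$ for $v\ne w$. The result is a $3$-flat anchored graph, and all vertices of its root region are near. Apply Lemma~\ref{lem:det} and Theorem~\ref{thm:routing}; all penalties are zero. For each vertex $u$, attach a new copy $f(u)$ of $u$ to $\phi(u)$ by a pendant edge. By Theorem~\ref{thm:routing}(b), $f$ has additive distortion $O(\eps D)$, and the treewidth is $O(1/\eps)$. All steps take polynomial time. \qed

\section{Graph Minor Structure (Proof of Theorem~\ref{thm:planar}, General Case)}\label{sec:structure}

A graph is \emph{$h$-almost-embeddable} if deleting at most $h$ \emph{apices} leaves the union of a graph $G_0$, drawn on a surface of Euler genus at most $h$, and at most $h$ disjoint \emph{vortices}. A vortex meets $G_0$ exactly in its \emph{perimeter} $x_1,\dots,x_p$. The perimeter lies in this order on the boundary of a disc whose interior avoids $G_0$, and these discs are disjoint. The vortex has a path decomposition $X_1,\dots,X_p$ of width at most $h$ with $x_i\in X_i$. The graph is \emph{strongly} $h$-almost-embeddable if every neighbor of an apex is an apex or a vortex vertex.

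In a tree decomposition, an \emph{adhesion set} is the intersection of two adjacent bags. The \emph{torso} of a bag is the graph it induces, with each of its adhesion sets made into a clique.

\begin{theorem}[\cite{RS03,DT14}; see also \cite{DMW17}]\label{thm:RS}
For every graph $K$ there is $h$ such that every $K$-minor-free graph has a tree decomposition with adhesion sets of size at most $h$ and $h$-almost-embeddable torsos. If $K$ is an apex graph, the torsos can be taken to be strongly $h$-almost-embeddable.
\end{theorem}

The next lemma adapts the argument for layered treewidth in~\cite{DMW17}.

\begin{lemma}\label{lem:vortex}
Every connected strongly $h$-almost-embeddable graph is $O(h^2)$-flat.
\end{lemma}
\begin{proof}
Let $\tau$ be a rooted spanning tree. In each disc, add to $G_0$ a path through the perimeter and a center adjacent to the whole perimeter. Add a new root adjacent to the centers, and also to the root of $\tau$ if that is a non-perimeter vertex of $G_0$. The resulting graph $G_0'$ has Euler genus $O(h)$.

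Define a spanning tree of $G_0'$ as follows. The neighbors of the new root are its children, and each perimeter vertex is a child of its center. Every other vertex keeps its $\tau$-parent, to which it is joined by an edge of $G_0$ because the embedding is strong. Apart from the added vertices, a root path of this tree is a vertical path of $\tau$ with at most one perimeter vertex.

Apply Lemma~\ref{lem:genus}. In each bag, delete the added vertices, replace each perimeter vertex $x_i$ by $X_i$, and add all apices. For each vortex vertex $v$, the set $\{x_i:v\in X_i\}$ is connected in $G_0'$. So we obtain a tree decomposition of the original graph, and each bag is covered by $O(h^2)$ root paths of $\tau$.
\end{proof}

Let $G$ have diameter $D$, and root the decomposition of Theorem~\ref{thm:RS}. As before, let $d$ be $d_G$ with one extra point $w$ at distance $D$ from all others. Give each torso edge the length that $d$ assigns to its ends; distances in the torso then agree with $d$.

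A \emph{ported host} for a torso is a host with a tree decomposition and some designated vertices called \emph{ports}. For each singleton and each adhesion set $K$ of the torso, it has one port copying each vertex of $K$, and the ports of $K$ lie in a common bag. The following reduction is the clique-sum argument of~\cite{FL22}.

\begin{lemma}\label{lem:glue}
Suppose that each torso has a (possibly random) ported host of width at most $W$ in which any two ports $p,p'$ satisfy $\E[d_H(p,p')]\le d(p,p')+\eps D$. Then $G$ embeds into treewidth $W+h$ with expected additive distortion $\eps D$. If the hosts are deterministic, so is the embedding.
\end{lemma}
\begin{proof}
For each non-root torso, take the ports of its adhesion set in the parent's host. Join them to all vertices of its own host, add them to all its bags, and link the two tree decompositions at the bag holding these ports. Map each $u$ to its singleton port in the highest torso containing $u$.

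Let $x$ be the lowest common ancestor of the highest torsos of $u$ and $v$. A shortest $u$--$v$ path crosses, in order, the adhesion sets on the way from the torso of $u$ up to $x$ and then down to the torso of $v$. The added edges follow it without loss from $f(u)$ to a port $p$ of $x$, and from a port $p'$ of $x$ to $f(v)$. Here $d(u,v)=d(u,p)+d(p,p')+d(p',v)$, and $p,p'$ do not depend on the random choices. So the only error is the one between $p$ and $p'$.
\end{proof}

To finish the proof of Theorem~\ref{thm:planar}, let $G$ exclude an apex graph. Each torso is connected and has diameter at most $D$. Attach $w$ to it by a pendant edge of length $D$; the result is $O(h^2)$-flat by Lemma~\ref{lem:vortex}. Apply Lemma~\ref{lem:det} and Theorem~\ref{thm:routing}. For each singleton or adhesion set $K$, add a new bag consisting of the ports of $K$ and a bag containing $\phi(K)$, and join the port of each $u\in K$ to $\phi(u)$. Theorem~\ref{thm:routing}(b) and Lemma~\ref{lem:glue} complete the proof. \qed

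\section{Stochastic Embedding of Minor-free Graphs (Proof of Theorem~\ref{thm:minor})}\label{sec:minor}

The main step is the following lemma. We prove it in Sections~\ref{sec:forest}--\ref{sec:charge} and deduce the theorem in Section~\ref{sec:finish}.

\begin{lemma}\label{lem:main}
Let $G$ be a $\kappa$-flat anchored graph of diameter at most $4D/\eps$ such that $G-N[w]$ has Euler genus at most $g$. Let $\mu$ be a probability distribution on short paths. Then $G$ has a $(b,k')$-decomposition with
\[
b=O(1),\qquad k'=O\big(\eps^{-1}\log\tfrac1\eps\log\log\tfrac1\eps\big),\qquad \E_{P\sim\mu}[\pen(P)]=O(\eps D),
\]
where the constants depend only on $\kappa$ and $g$.
\end{lemma}

\subsection{Forests with Cheap Root Paths}\label{sec:forest}

\begin{theorem}[Clustering chains~\cite{CCCLPP25}]\label{thm:chain}
For each $r$ there are constants $\gamma,\eta$ with the following property. Let $G$ be a connected $K_r$-minor-free graph with edge lengths greater than $1$. One can efficiently sample successively coarser partitions $\cC_0,\dots,\cC_{i_1}=\{V(G)\}$, with $i_1=\log\mathrm{diam}(G)+O(1)$, such that:
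\begin{itemize}[itemsep=0pt]
\item each cluster of $\cC_i$ induces a connected graph of diameter at most $2^i$;
\item each edge $e$ joins different clusters of $\cC_i$ with probability at most $\gamma|e|/2^i$;
\item in each cluster of $\cC_{i+1}$, contracting its children in $\cC_i$ gives a graph of hop-diameter less than $\eta$.
\end{itemize}
\end{theorem}

Scale the lengths so that the theorem applies and $\eps D\ge1$. Discard the levels below $i_0=\lfloor\log(\eps D)\rfloor$, and call the clusters of $\cC_{i_0}$ \emph{bottom} clusters. The number of remaining levels is $J=O(\log\frac1\eps)$. We treat clusters on different levels as distinct. Define the \emph{mass} of $X\in\cC_i$ by
\[
m(X)=\min\{2^i,D\}\cdot\Pr_{P\sim\mu}[P\text{ meets }X].
\]
A short path meets at most $1+\gamma D/2^i$ clusters of $\cC_i$ in expectation. So we can fix a chain with
\begin{equation}\label{eq:budget}
\sum_Xm(X)=O(DJ).
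\end{equation}
For $\lambda>0$ and a region $R$, put
\[
a(X,\lambda)=\begin{cases}\min\{1,m(X)/\lambda\}&\text{if }m(X)>\lambda/(\eta J),\\0&\text{otherwise,}\end{cases}
\qquad A_R(\lambda)=\sum_{X\subseteq R}a(X,\lambda).
\]

\begin{lemma}\label{lem:forest}
For every region $R$ and $\lambda>0$, there is a rooted spanning forest $\Phi$ of $G$ with the following properties, where $\pi(z)$ denotes the root of the tree containing $z$.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item At most $A_R(\lambda)$ roots are far vertices of $R$.
\item Every root path $Y$ satisfies $\E_{P\sim\mu}\big[\max_{z\in P\cap Y}(d(z,\pi(z))-\eps D)^+\big]\le6\lambda$, where an empty maximum is $0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a cluster \emph{open} if its mass exceeds $\lambda$ or it is not contained in $R$. The parent of an open cluster is open, and so is $V(G)$. The \emph{cells} are the maximal non-open clusters and the open bottom clusters. They partition $V(G)$.

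We give each cell at most one pointer to an adjacent cell. Open bottom clusters get none. Now consider an open cluster $X$ above the bottom level. Its \emph{targets} are its open children, or one arbitrary child if no child is open. Every other child of $X$ is a cell. It points one step along a fewest-hop path to the targets in the graph of children. If that step enters an open child, it points to an adjacent cell inside that child.

A pointer path starting at a non-open cell stays inside the parent of that cell. Its levels never increase, and it has at most $\eta$ non-open cells on each level. In particular, the pointers form a forest.

Give each non-open cell $X$ the weight $\lambda\,a(X,\lambda)\le\lambda$, and give open cells weight $0$. Process the cells from the leaves toward the roots. Delete the pointer of a cell whenever a remaining pointer path ending at that cell has weight at least $\lambda$. Afterwards every pointer path has weight less than $2\lambda$. Its non-open cells of weight zero have total mass at most $\eta J\cdot\lambda/(\eta J)=\lambda$. So the non-open cells on any pointer path have total mass at most $3\lambda$.

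To obtain $\Phi$, take one edge for each pointer and a spanning tree of each cell. Orient that tree toward the outgoing edge, or toward an arbitrary root if there is none.

For (ii), a vertex $z$ in an open bottom cluster has $d(z,\pi(z))\le\eps D$. A vertex $z$ in a non-open cell $X\in\cC_i$ has $\pi(z)$ in the parent of $X$, so $d(z,\pi(z))\le2\min\{2^i,D\}$. The expectation is thus at most twice the mass of the non-open cells on a pointer path.

For (i), there are three kinds of roots.
\begin{itemize}[itemsep=0pt]
\item An open bottom cluster that contains a far vertex of $R$ lies inside $R$, so its mass exceeds $\lambda$.
\item An open non-bottom cluster without open children also lies inside $R$ and has mass exceeding $\lambda$.
\item Each deleted pointer is witnessed by a path of weight at least $\lambda$, and these paths are disjoint.
\end{itemize}
The first two kinds are counted by the clusters of mass above $\lambda$ in $A_R(\lambda)$. The third kind is counted by the non-open cells.
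\end{proof}

\subsection{Cutting One Region}

We use guards, $\Gamma_R$ and $Q$ as in Section~\ref{sec:guards}. Set $q^*=c_0+2$, and let $k\ge2q^*$ be an integer. The difficulty is to cut $R$ with $O(k)$ root paths of $\Phi$ while using only $O(1)$ radial paths and $O(1)$ guards.

\begin{lemma}\label{lem:cut}
Let $R$ be a region with $q\le q^*$ guards, let $A_R(\lambda)\le k^2$, and let $\Phi$ be given by Lemma~\ref{lem:forest}. Let $\omega$ be nonnegative weights on $\Gamma_R$, not all zero. Then there is $S\subseteq R$ such that:
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item the near vertices of $S$ lie on $O(1)$ radial paths, and its far vertices lie on $O(k)$ root paths of $\Phi$;
\item for each component $R'$ of $G[R\setminus S]$, there is a set $U\supseteq R'$ in $\Gamma_R$ with $\omega(U)\le\omega(\Gamma_R)/2$ such that $R'$ has a family of at most $1+\max\{c_0,|Q\cap U|\}$ guards.
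\end{enumerate}
\end{lemma}
\begin{proof}
Write $\Gamma=\Gamma_R$. Let each near vertex of $R$ keep its parent in the shortest-path forest, and attach each vertex of $\partial R$ to an adjacent terminal. Let each far vertex keep its parent in $\Phi$, which lies in $R$. This partitions $\Gamma$ into $q$ \emph{guard trees} and at most $k^2$ \emph{free trees}. Free trees consist of far vertices, so they avoid $N[w]$. Within $R$, a path in any of these trees is covered by two radial paths and two root paths of $\Phi$, with the radial paths covering its near vertices.

\medskip\noindent\emph{Blocks.}
Contract the trees and run a breadth-first search from one guard tree. This arranges the trees in layers. The trees and the search edges form a spanning tree $\tau$ of $\Gamma$, which we root at the terminal in layer $0$. A root path of $\tau$ meets at most one tree in each layer, and meets it in a path.

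For an offset $\alpha\in\{1,\dots,k\}$ and $j\ge1$, let \emph{block $j$} consist of the three layers starting at layer $3(\alpha+(j-1)k)$. Different offsets use disjoint layers, and at least $k/2$ offsets avoid all guard trees. So we can fix an offset whose blocks contain no guard tree and at most $2k$ free trees in total.

Let $T$ be a tree in a block, adjacent to $\delta_T$ other trees of that block. Root $T$ as in $\tau$. Apply Lemma~\ref{lem:helly} in $G[V(T)]$ to the connected sets that are adjacent to two different other trees of the block. If $m\ge2$, then $Y$ is nonempty and connected, and each of the $m$ components is adjacent to $Y$ and to two other trees. This gives a bipartite minor of Euler genus at most $g$. Euler's formula yields $3m\le2(m+\delta_T-1+g)$, so in all cases $m\le2\delta_T+2g+1$. Hence $O(\delta_T+1)$ root paths of $T$ meet all these connected sets.

Extend these paths along $\tau$ to the first layer of the block, and let $K_j$ be their union over the trees of block $j$. By sparsity, $\sum_T\delta_T=O(k)$. So $K=\bigcup_jK_j$ consists of $O(k)$ paths in free trees.

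Every path from a layer before block $j$ to a layer after it meets $K_j$. Indeed, such a path has a subpath inside the block that visits at least three trees. Somewhere this subpath enters a tree from one tree and leaves it for a different one, and the stretch in between meets $K_j$.

\medskip\noindent\emph{Holes.}
Let $I_j$ be the union of $K_j$ and the layers before block $j$; it is root-closed in $\tau$. A \emph{hole of order $j$} is a component of $\Gamma-I_j$ that contains a vertex after block $j$. We regard $V(\Gamma)$ as the hole of order $0$. A hole $C$ of order $j\ge1$ has the following properties:
\begin{itemize}[itemsep=0pt]
\item $N(C)\subseteq K_j$;
\item $V(\Gamma)\setminus C$ is root-closed, and hence connected;
\item $N[C]$ lies inside a hole of order $j-1$.
\end{itemize}

Let $C$ be a hole of the largest order $j$ such that $\omega(C)>\omega(\Gamma)/2$. Let $Z$ be given by Lemma~\ref{lem:step} for $\tau$, $Q$ and $\omega$. Let $\cE$ be the set of holes of order $j+1$ that lie in $C$ and meet $Z$, and let $V_\cE$ be their union. Define
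\[
S=N(C)\ \cup\ \bigcup_{E\in\cE}N(E)\ \cup\ \big((Z\cap C)\setminus(Q\cup V_\cE)\big).
\]
The first two sets lie in $K$. The third has no vertex before block $j$ or after block $j+1$, so it lies in at most $3k+3$ consecutive layers. As $Z$ consists of $O(1)$ root paths, $S$ is covered by $O(k)$ paths inside trees. Only $O(1)$ of them lie in guard trees. This proves (i).

\medskip\noindent\emph{Guards.}
A connected set of $\Gamma$ gives a connected set of $G$ by expanding terminals. For each component $R'$ we list candidate guards, and keep those adjacent to $R'$. The candidates that are not single terminals meet $N(R')$ only in $S$. There are three cases.

If $R'\subseteq E$ for some $E\in\cE$, take $U=E$, which is light by the choice of $C$. Use $V(\Gamma)\setminus E$ and the terminals in $E$.

If $R'$ is disjoint from $C$, take $U=V(\Gamma)\setminus C$. Use $N[C]$ and the terminals in $U$.

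Otherwise $R'\subseteq C\setminus V_\cE$. Then $R'$ avoids $Z$; let $U$ be the component of $\Gamma-Z$ containing it, which is light by Lemma~\ref{lem:step}(i). Put $X=(S\cap C)\cup V_\cE$. Use $V(\Gamma)\setminus C$, the terminals in $C\setminus V_\cE$, and the components of $\Gamma[X]$.

To count the guards in this case, note that every component of $\Gamma[X]$ contains a vertex of $Z$. If it is adjacent to $R'$, it therefore contains a vertex of $N(U)$. Terminals adjacent to $R'$ also lie in $N(U)$. A vertical path inside $Z\setminus Q$ meets $C$ in a subpath, since the complement of $C$ is root-closed, and this subpath lies in $X$. So each of the $c_0$ sets in Lemma~\ref{lem:step}(ii) accounts for at most one guard other than $V(\Gamma)\setminus C$.
\end{proof}

\subsection{Charging the Cuts (Proof of Lemma~\ref{lem:main})}\label{sec:charge}

Let $k=\max\{2q^*,\lceil\eps^{-1}J\log(2J)\rceil\}$, $n=|V(G)|$ and $\lambda_0=\eps D/(nk)$. The \emph{threshold} $\lambda(R)$ of a region is the least $\lambda\in\{\lambda_0,2\lambda_0,4\lambda_0,\dots\}$ with $A_R(\lambda)\le k^2$. Thresholds do not increase on passing to subregions.

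We cut each region $R$ by Lemma~\ref{lem:cut} with $\lambda=\lambda(R)$, and use the roots of $\Phi$ as portals. The weights $\omega$ depend on the number $q$ of guards.
\begin{itemize}
\item \emph{Guard step} ($q=q^*$). Put unit weights on the terminals. Each child has at most $1+\max\{c_0,q^*/2\}<q^*$ guards.
\item \emph{Mass step} ($q<q^*$). If $\lambda>\lambda_0$, put weight $a(X,\lambda/2)$ on one vertex of each cluster $X\subseteq R$. Each child $R'$ then has $A_{R'}(\lambda/2)\le A_R(\lambda/2)/2$. If $\lambda=\lambda_0$, put unit weights on $R$. In both cases each child has at most $q^*$ guards.
\end{itemize}
The separator of a mass step is nonempty, and all children of a guard step are mass steps. So the tree has at most $3n$ nodes, and it is an $(O(1),O(k))$-decomposition.

Fix $\lambda>\lambda_0$ and consider the nodes with threshold $\lambda$. Each has $A_R(\lambda/2)>k^2$. If two of them are nested and perform the same type of step, then a mass step with threshold $\lambda$ occurs on the way from the upper to the lower one. So $A_R(\lambda/2)$ drops by a factor of at least two between them.

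Hence, for each type of step and each $i\ge0$, the nodes with $2^ik^2<A_R(\lambda/2)\le2^{i+1}k^2$ have disjoint regions. There are at most $A(\lambda/2)/(2^ik^2)$ of them, where $A(\cdot)=\sum_Xa(X,\cdot)$. In total, at most $4A(\lambda/2)/k^2$ nodes have threshold $\lambda$.

By Lemmas~\ref{lem:forest}(ii) and~\ref{lem:cut}(i), a node with threshold $\lambda$ contributes $O(k\lambda)$ to $\E[(\pen(P)-\eps D)^+]$. Therefore
\[
\E[\pen(P)]\le\eps D+O(nk\lambda_0)+O(1/k)\sum_X\sum_\lambda\lambda\,a(X,\lambda/2).
\]
Fix a cluster $X$. The thresholds $\lambda\le2m(X)$ contribute at most $4m(X)$ to the inner sum. At most $\log(\eta J)+1$ other thresholds contribute, each of them $2m(X)$. By \eqref{eq:budget},
\[
\E[\pen(P)]=O\big(\eps D+DJ\log(2J)/k\big)=O(\eps D).\tag*{\qed}
\]

\subsection{Completing the Embedding}\label{sec:finish}

Let $W=\eps^{-1}\log\frac1\eps\log\log\frac1\eps$.

\paragraph{From one distribution to all pairs.}
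Let $G$ be as in Lemma~\ref{lem:main}. Call the left side of Theorem~\ref{thm:routing}(b), minus $|P|$, the \emph{excess} of $P$. It depends only on the ends of $P$ and on $(H,\phi)$. It is always between $-D$ and $O(D)$, since penalties are at most $D$. For every $\mu$, Lemma~\ref{lem:main} and Theorem~\ref{thm:routing} give a pair $(H,\phi)$ of width $O(W)$ with average excess $O(\eps D)$. By the minimax theorem, there is a distribution over such pairs in which \emph{every} short path has expected excess $O(\eps D)$. Multiplicative weights over the pairs of ends~\cite{AHK12} find such a distribution in $O(\eps^{-2}\log n)$ rounds.

\paragraph{One torso.}
Now let $G$ be $K_r$-minor-free with diameter $D$. Let $G_x$ be a torso from Theorem~\ref{thm:RS}, with apex set $A$, and let $\Delta=D/\eps$. In each component of $G_x-A$, pick a vertex $v_0$. Cut the component into \emph{bands} according to the distance from $v_0$, using intervals of length $\Delta$ with a uniformly random offset. The components of the bands are the \emph{pieces}.

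We turn a piece $R$ into an anchored graph $G_R$. Add a vertex $w$ to $G_x[R]$, with edges of length $\Delta$ to the following vertices of $R$: the vortex vertices, the vertices with a neighbor in an earlier band, and $v_0$ if it lies in $R$. We check the hypotheses of Lemma~\ref{lem:main}.
\begin{itemize}[itemsep=0pt]
\item Following a shortest path toward $v_0$, every vertex of $R$ reaches $N(w)$ within distance $\Delta$. So $G_R$ has diameter at most $4\Delta$.
\item The graph $G_R-N[w]$ has Euler genus at most $h$.
\item Join $w$ to $v_0$ and to all vortex vertices of $G_x-A$, and take the component of $w$. Declaring $w$ an apex, and $v_0$ a one-vertex vortex if needed, shows that this graph is strongly $(h+1)$-almost-embeddable. It has $G_R$ as a minor, by contracting the earlier bands into $w$. So $G_R$ is $O(h^2)$-flat.
\end{itemize}
We equip $G_R$ with the restriction of the metric $d$ of Section~\ref{sec:structure}. For each piece, sample $(H,\phi)$ from the distribution above, and link the resulting tree decompositions arbitrarily.

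For each singleton or adhesion set $K$, create a new bag with the ports of $K$. If $K\setminus A$ lies in one piece, include in it a bag containing $\phi(K\setminus A)$, attach it there, and join the port of each $u\in K\setminus A$ to $\phi(u)$. Otherwise attach the new bag anywhere. Finally add \emph{hubs}: copies of the apices and of one arbitrary vertex, placed in all bags and joined to all vertices. The width is $O(W)$.

Consider ports $p,p'$ that copy $u\in K$ and $u'\in K'$, and a shortest $u$--$u'$ path $P$ in $G_x$. If $P$ meets $A$, a hub preserves the distance exactly. Otherwise $V(P)\cup((K\cup K')\setminus A)$ is a connected set of diameter at most $3D$ in $G_x-A$. With probability at least $1-3\eps$ it lies in a single piece. In that case $P$ is a short path of the piece, and the expected error is $O(\eps D)$. In the remaining case the route through a hub has length at most $2D$. Thus $\E[d_H(p,p')]\le d(p,p')+O(\eps D)$, and Lemma~\ref{lem:glue} gives the embedding.

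The decomposition of Theorem~\ref{thm:RS} can be computed in polynomial time~\cite{DHK05}. So can each step above: the families in Lemma~\ref{lem:helly} are closed under taking connected supersets, so it suffices to test components. We may assume $1/\eps\le n$, as otherwise $G$ itself is a valid host. This proves Theorem~\ref{thm:minor}. \qed

\section{Treewidth Lower Bound (Proof of Theorem~\ref{thm:lb})}\label{sec:lb}

Let $k\ge16$ be a power of two. Take the $M\times M$ grid with unit edges, where $M=128k^2$, and join an apex to all its vertices by edges of length $2k$. This graph $G$ is $K_6$-minor-free and has diameter $D=4k$. The distance between grid vertices $u,v$ is $\min\{\|u-v\|_1,4k\}$.

A \emph{test pair} consists of two vertices in the same row or column at distance at most $k$. There are at most $2M^2k$ test pairs. Fix a dominating embedding $f$ into a graph $H$ of treewidth less than $k$. A test pair is \emph{$s$-bad} if its additive error exceeds $s$.

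\begin{claim}\label{clm:lb}
For each $s\in\{1,2,4,\dots,k/2\}$, at least a $2^{-19}/s$ fraction of the test pairs is $s$-bad.
\end{claim}
\begin{proof}
Partition the grid into boxes of side $L=256ks$. Within a box, call a row or column \emph{broken} if it contains at least $k^2/64$ bad pairs. We show that in every box, more than $L/16$ rows or more than $L/16$ columns are broken. This gives at least $(M/L)^2\cdot Lk^2/1024$ bad pairs, which is at least a $2^{-19}/s$ fraction.

Suppose that this fails for some box. A vertex is \emph{weak} in a line (a row or column of the box) if it belongs to at least $k/4$ bad pairs of that line. An unbroken line has fewer than $k/8$ weak vertices, so consecutive non-weak vertices are at distance at most $k/4$. Two such vertices both form test pairs with at least $k-1$ vertices of the line, so some vertex forms a non-bad pair with both.

It follows that the images of all non-weak vertices of an unbroken line lie in one connected subgraph of $H$, which is a union of shortest paths of non-bad pairs of that line. Call this subgraph the \emph{trace} of the line.

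The traces of two parallel lines at distance at least $2s$ are disjoint. Indeed, suppose that the paths of non-bad pairs $(u,v)$ and $(u',v')$, both listed in the same direction, share a vertex. Let $\ell=d_G(u,v)+d_G(u',v')$. Then
\[
d_G(u,v')+d_G(u',v)\le\ell+2s<4k.
\]
So both terms on the left are grid distances. Their sum is then at least $\ell+4s$, a contradiction.

Call a vertex of the box \emph{good} if its row and column are unbroken and it is weak in neither. At least $3/4$ of the vertices are good. So we can choose $q=L/(2s)=128k$ rows and $q$ columns, each at spacing $2s$, with at least $\frac34q^2$ good crossing points.

Take a bag of $H$ whose removal leaves at most half of the images of these points in each component. It meets the traces of at most $k$ chosen rows and at most $k$ chosen columns. Form the bipartite graph on the other chosen rows and columns whose edges are the good crossing points. It has at least $\frac34q^2-2kq=\frac{47}{64}q^2$ edges.

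If its components have $a_i$ rows, $b_i$ columns and $e_i$ edges, then $\sum_i\sqrt{e_i}\le\sum_i\sqrt{a_ib_i}\le q$. Hence $\max_ie_i\ge(\frac{47}{64})^2q^2>q^2/2$. The traces of this largest component form a connected subgraph of $H$ that avoids the bag and contains more than half of the points. This is a contradiction.
\end{proof}

The error of a pair is at least the sum of $s/2$ over the values of $s$ for which it is $s$-bad. By Claim~\ref{clm:lb}, the average error over the test pairs is at least $2^{-20}\log k$. This holds for every $f$ and $H$ as above. So in any distribution over such embeddings, some pair has expected error at least $2^{-22}\frac{\log k}{k}\cdot D$. Choosing $k$ to be the largest power of two with $2^{-22}\frac{\log k}{k}>\eps$ gives $k=\Theta(\eps^{-1}\log\frac1\eps)$, which proves Theorem~\ref{thm:lb}. \qed

\begin{thebibliography}{CCLMST24}
\small

\bibitem[AHK12]{AHK12} S.~Arora, E.~Hazan, and S.~Kale. The multiplicative weights update method: a meta-algorithm and applications. \emph{Theory of Computing}, 2012.

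\bibitem[CG04]{CG04} D.~E. Carroll and A.~Goel. Lower bounds for embedding into distributions over excluded minor graph families. \emph{ESA}, 2004.

\bibitem[CCCLPP25]{CCCLPP25} H.-C. Chang, V.~Cohen-Addad, J.~Conroy, H.~Le, Ma.~Pilipczuk, and Mi.~Pilipczuk. Embedding planar graphs into graphs of treewidth $O(\log^3n)$. \emph{SODA}, 2025. arXiv:2411.00216.

\bibitem[CCLMST23]{CCLMST23} H.-C. Chang, J.~Conroy, H.~Le, L.~Milenkovi\'c, S.~Solomon, and C.~Than. Covering planar metrics (and beyond): $O(1)$ trees suffice. \emph{FOCS}, 2023. arXiv:2306.06215.

\bibitem[CCLMST24]{CCLMST24} H.-C. Chang, J.~Conroy, H.~Le, L.~Milenkovi\'c, S.~Solomon, and C.~Than. Shortcut partitions in minor-free graphs: Steiner point removal, distance oracles, tree covers, and more. \emph{SODA}, 2024. arXiv:2308.00555.

\bibitem[CFKL20]{CFKL20} V.~Cohen-Addad, A.~Filtser, P.~N. Klein, and H.~Le. On light spanners, low-treewidth embeddings and efficient traversing in minor-free graphs. \emph{FOCS}, 2020. arXiv:2009.05039.

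\bibitem[CLPP23]{CLPP23} V.~Cohen-Addad, H.~Le, Ma.~Pilipczuk, and Mi.~Pilipczuk. Planar and minor-free metrics embed into metrics of polylogarithmic treewidth with expected multiplicative distortion arbitrarily close to 1. \emph{FOCS}, 2023. arXiv:2304.07268.

\bibitem[DHK05]{DHK05} E.~D. Demaine, M.~Hajiaghayi, and K.~Kawarabayashi. Algorithmic graph minor theory: decomposition, approximation, and coloring. \emph{FOCS}, 2005.

\bibitem[DJM$^+$20]{DJMMUW20} V.~Dujmovi\'c, G.~Joret, P.~Micek, P.~Morin, T.~Ueckerdt, and D.~R. Wood. Planar graphs have bounded queue-number. \emph{J.~ACM}, 2020.

\bibitem[DMW17]{DMW17} V.~Dujmovi\'c, P.~Morin, and D.~R. Wood. Layered separators in minor-closed graph classes with applications. \emph{J.~Combin. Theory Ser.~B}, 2017. arXiv:1306.1595.

\bibitem[DT14]{DT14} Z.~Dvo\v{r}\'ak and R.~Thomas. List-coloring apex-minor-free graphs. arXiv:1401.1399, 2014.

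\bibitem[Epp03]{Epp03} D.~Eppstein. Dynamic generators of topologically embedded graphs. \emph{SODA}, 2003.

\bibitem[Fil20]{Fil20} A.~Filtser. Scattering and sparse partitions, and their applications. \emph{ICALP}, 2020. arXiv:2001.04447.

\bibitem[FL22]{FL22} A.~Filtser and H.~Le. Low treewidth embeddings of planar and minor-free metrics. \emph{FOCS}, 2022. arXiv:2203.15627.

\bibitem[FKS19]{FKS19} E.~Fox-Epstein, P.~N. Klein, and A.~Schild. Embedding planar graphs into low-treewidth graphs with applications to efficient approximation schemes for metric problems. \emph{SODA}, 2019.

\bibitem[KPR93]{KPR93} P.~N. Klein, S.~A. Plotkin, and S.~Rao. Excluded minors, network decomposition, and multicommodity flow. \emph{STOC}, 1993.

\bibitem[Le26]{Le26} H.~Le. Planar graphs embed into graphs with treewidth $O(\log n/\epsilon)$. arXiv:2611.31072, 2026.

\bibitem[LT79]{LT79} R.~J. Lipton and R.~E. Tarjan. A separator theorem for planar graphs. \emph{SIAM J. Appl. Math.}, 1979.

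\bibitem[Mad67]{Mad67} W.~Mader. Homomorphieeigenschaften und mittlere Kantendichte von Graphen. \emph{Math. Ann.}, 1967.

\bibitem[RS86]{RS86} N.~Robertson and P.~D. Seymour. Graph minors. II. Algorithmic aspects of tree-width, \emph{J.~Algorithms}, 1986; and Graph minors. V. Excluding a planar graph, \emph{J.~Combin. Theory Ser.~B}, 1986.

\bibitem[RS03]{RS03} N.~Robertson and P.~D. Seymour. Graph minors. XVI. Excluding a non-planar graph. \emph{J.~Combin. Theory Ser.~B}, 2003.

\bibitem[Tho04]{Tho04} M.~Thorup. Compact oracles for reachability and approximate distances in planar digraphs. \emph{J.~ACM}, 2004.

\end{thebibliography}
\end{document}
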